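# Bounded holomorphic functions without the approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smoothly bounded star-shaped pseudoconvex domain in $\mathbb C^3$, a bounded pseudoconvex domain in $\mathbb C^2$, and a Riemann surface whose algebras $H^\infty$ fail the approximation property. We prove that the space $\mathcal H^\infty$ of bounded Dirichlet series also fails it. Combined with the recent cotype–cotype theorem, our method shows that $H^\infty(B_X)$ fails the approximation property for every infinite-dimensional complex Banach space $X$.

## 1. Introduction

A Banach space has the *approximation property* (AP) if its identity can be approximated by finite-rank operators, uniformly on compact sets. We study this property for the space $H^\infty(U)$ of bounded holomorphic functions on $U$. Scalars are complex, and $B_X$ is the open unit ball of $X$.

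### Previous results

Whether $H^\infty(\mathbb D)$ has the AP is a classical open problem; see [Br]. Bourgain and Reinov [BR] proved that it has the AP "up to a logarithm". Abstract uniform algebras can fail the AP [Mi]. However, I know of no earlier example of a domain in $\mathbb C^n$, or of a Riemann surface, whose $H^\infty$ fails it.

In infinite dimensions, Mujica [Mu] proved that the natural predual of $H^\infty(B_X)$ has the AP exactly when $X$ does. The known negative results for $H^\infty(B_X)$ itself come from its complemented subspaces $\mathcal P({}^mX)$ of homogeneous polynomials. For example, $\mathcal P({}^m\ell_p)$ fails the AP when $1<p\le m$ (Dineen and Mujica [DM], extended by Pérez [Pe]).

That approach cannot decide the cases of $\ell_1$, $c_0$ or Tsirelson's original space, because there every $\mathcal P({}^mX)$ has the AP [AS, Ry, Al]. The case of $c_0$ is of particular interest, since $H^\infty(B_{c_0})$ is isometric to the space $\mathcal H^\infty$ of Dirichlet series bounded in the right half-plane [HLS].

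### New results

We use Szankowski's theorem [Sz] that $B(\ell_2)$, the dual of the trace class, fails the AP. The AP passes to complemented subspaces.

**Theorem A.** *There exists $U$ of each of the following kinds such that $H^\infty(U)$ contains a complemented copy of the dual of every separable Banach space, and therefore fails the AP:*

1. *a bounded star-shaped pseudoconvex domain in $\mathbb C^3$ with $C^\infty$ boundary;*
2. *a connected open Riemann surface;*
3. *a bounded pseudoconvex domain in $\mathbb C^2$.*

**Theorem B.** *Let $X$ be an infinite-dimensional Banach space such that* (i) *$X$ has no finite cotype, or* (ii) *$X^*$ has no finite cotype, or* (iii) *$X$ is $K$-convex. Then $H^\infty(B_X)$ contains a complemented copy of $B(\ell_2)$, and therefore fails the AP.*

*This applies to $c_0$, $\ell_1$ and Tsirelson's original space. In particular, $\mathcal H^\infty$ fails the AP.*

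**Corollary C.** *$H^\infty(B_X)$ fails the AP for every infinite-dimensional Banach space $X$.*

Corollary C uses Theorem 1.1 of the preprint [OA]: *a nonzero real Banach space with the AP is $K$-convex if it and its dual both have finite cotype.* Theorems A and B do not depend on [OA]. The problem for the disc, and for finite-dimensional balls and polydiscs, is not settled here.

### Method

Contreras, Gómez-Cabello and Rodríguez-Piazza [CGR, Section 3] show that non-compact composition operators on $\mathcal H^\infty$ fix a copy of $\ell_\infty$. They take Beurling's interpolating functions $g_n$, which satisfy $\sum|g_n|\le M$, and compose them with the single function $2^{-s}$. They then recover the coefficients of $\sum\alpha_ng_n(2^{-s})$ at points tending to the boundary.

We replace these points by compact sets, and the scalars $\alpha_n$ by elements of finite-dimensional spaces $F_n$ that can be recovered on those sets. This gives a complemented copy of $(\bigoplus F_n)_\infty$. The rest of the work is to place the right spaces $F_n$ near the boundary.

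## 2. The gluing principle

In this section $U$ is a connected complex manifold or a connected open subset of a Banach space, with a base point $o$. For balls and star-shaped domains we take $o=0$. Write $\|f\|_K=\sup_K|f|$ and $M_n=B(\ell_2^n)$.

Call $Y$ a *factor* of $Z$ if $I_Y=TS$ for bounded operators $S:Y\to Z$ and $T:Z\to Y$. Equivalently, $Z$ contains a complemented copy of $Y$. We use two standard facts (compare Johnson [Joh]).

* **(F1)** $B(\ell_2)$ is a factor of $(\bigoplus M_n)_\infty$.
* **(F2)** If $Y_1\subset Y_2\subset\cdots$ are finite-dimensional with dense union in $Y$, then $Y^*$ is a factor of $(\bigoplus Y_n^*)_\infty$.

In both cases $S$ is the sequence of compressions or restrictions, and $T$ is the pointwise limit along a free ultrafilter.

**Definition.** Let $F$ be finite-dimensional and let $K\subset U$ be compact. A *$C$-copy of $F$ on $K$* is a pair of linear maps $S:F\to H^\infty(U)$ and $T:H^\infty(U)\to F$ with
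$$TS=I,\qquad \|S\|\le1,\qquad \|Tf\|\le C\|f\|_K .$$
We say that $F$ *escapes in $U$ with constant $C$* if, for every $\varepsilon>0$, there are a $C$-copy of $F$ on some $K$ and a holomorphic $h:U\to\mathbb D$ with $h(o)=0$ and $\|1-h\|_K<\varepsilon$.

**Lemma 1.** *Let $(S_n,T_n)$ be a $C$-copy of $F_n$ on $K_n$. Suppose that $g_k\in H^\infty(U)$ satisfy*
$$\sum_k|g_k|\le M\ \text{ on }U,\qquad \sum_k|g_k-\delta_{kn}|\le\frac1{2C}\ \text{ on each }K_n .$$
*Then $(\bigoplus F_n)_\infty$ is a factor of $H^\infty(U)$.*

*Proof.* Put $Sy=\sum_k g_kS_ky_k$ and $Tf=(T_nf)_n$. A bounded pointwise limit of holomorphic functions is holomorphic, so $S$ maps into $H^\infty(U)$. We have $\|S\|\le M$, $\|T\|\le C$ and
$$\|T_nSy-y_n\|\le C\|Sy-S_ny_n\|_{K_n}\le\|y\|/2 .$$
Hence $TS$ is invertible, and $(TS)^{-1}T$ is a left inverse of $S$. ∎

**Proposition 2.** *If $F_1,F_2,\dots$ escape in $U$ with a common constant $C$, then $(\bigoplus F_n)_\infty$ is a factor of $H^\infty(U)$.*

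*Proof.* We construct Beurling-type functions by a telescoping formula, in the spirit of Jones [Jon].

Let $\mathcal S$ be the family of holomorphic maps $H:U\to\{|\arg w|<\pi/4\}$ with $H(o)=1$. By Harnack's inequality along chains of discs, $\mathcal S$ is locally uniformly bounded. If $h,K,\varepsilon$ are as in the definition, then $H=(1-h)^{-1/2}$ belongs to $\mathcal S$, and $\operatorname{Re}H\ge(2\varepsilon)^{-1/2}$ on $K$.

Put $\eta=1/(10C)$. Given $K_1,\dots,K_{n-1}$, choose $0<t_n<2^{-n}$ such that $t_n|H|\le2^{-n}\eta$ on these sets for all $H\in\mathcal S$. Then choose a $C$-copy of $F_n$ on a set $K_n$, and $H_n\in\mathcal S$, such that $|e^{-t_nH_n}|\le\eta$ on $K_n$. Define
$$p_n=\exp\Big(-\sum_{k\ge n}t_kH_k\Big),\qquad g_n=p_{n+1}-p_n=(1-e^{-t_nH_n})\,p_{n+1}.$$

For $|\arg w|<\pi/4$ we have
$$|1-e^{-w}|\le|w|\int_0^1e^{-x\operatorname{Re}w}dx\le\min\big\{|w|,\ \sqrt2\,(1-|e^{-w}|)\big\}.$$
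Thus $|g_n|\le\sqrt2(|p_{n+1}|-|p_n|)$, and so $\sum|g_n|\le\sqrt2$. On $K_n$,
$$\sum_{k<n}|g_k|\le\sqrt2|p_n|\le\sqrt2\eta,\qquad \sum_{k>n}|g_k|\le\eta,\qquad |1-g_n|\le|1-p_{n+1}|+|p_n|\le2\eta .$$
The total is less than $5\eta=1/(2C)$, so Lemma 1 applies. ∎

## 3. Unit balls: Theorem B and Corollary C

Let $\Gamma_n=\{(s,t)\in\mathbb C^n\times\mathbb C^n:|s|,|t|\le1\}$, with Euclidean norms. For $f$ holomorphic near $\Gamma_n$, put $\mathcal Df=(\partial_{s_i}\partial_{t_j}f(0))_{i,j}$. Cauchy's estimate for $(\lambda,\mu)\mapsto f(\lambda s,\mu t)$ gives
$$\|\mathcal Df\|_{M_n}\le\|f\|_{\Gamma_n}.\tag{1}$$

### 3.1. Two model balls

**Lemma 3.** *For every $n$ there is $N$ such that $M_n$ escapes in $\mathbb D^N$ with constant $48$.*

The multilinear part of the proof is in substance due to Cabello Sánchez, Pérez-García and Villanueva [CPV], who found uniformly complemented copies of $\ell_2^n$ in $c_0\widehat\otimes_\pi c_0$.

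*Proof.* Give $G=\{\pm1\}^n$ its uniform probability, and let $r_i$ be the coordinate functions. Let $b$ be a bilinear form on $\ell_\infty^n\times\ell_\infty(G)$ with matrix $(b_{i\omega})$. The Minkowski and Khinchin inequalities give
$$\Big(\sum_i|b(e_i,r_i)|^2\Big)^{1/2}\le\sum_\omega\Big(\sum_i|b_{i\omega}|^2\Big)^{1/2}\le\sqrt3\,\mathbb E_\epsilon\sum_\omega\Big|\sum_i\epsilon_ib_{i\omega}\Big|\le\sqrt3\,\|b\| .$$
Applying this twice, every four-linear form $B$ on $\ell_\infty^n\times\ell_\infty(G)\times\ell_\infty^n\times\ell_\infty(G)$ satisfies
$$\big\|(B(e_i,r_i,e_j,r_j))_{i,j}\big\|_{M_n}\le3\|B\| .$$

Let $N=1+2(n+2^n)$. Write the points of $\mathbb D^N$ as $(\lambda,x,\xi,y,\zeta)$, with $x,y\in\ell_\infty^n$ and $\xi,\zeta\in\ell_\infty(G)$. For $a\in M_n$ put
$$Sa=\sum_{i,j}a_{ij}\,x_i\,\mathbb E(\xi r_i)\;y_j\,\mathbb E(\zeta r_j).$$
Bessel's inequality gives $\|S\|\le1$.

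Fix $0<\lambda_0<1$ and let $K=\{\lambda_0\}\times\frac12\overline{\mathbb D}^{N-1}$. For $f\in H^\infty(\mathbb D^N)$, the four-linear form
$$B_f(x,\xi,y,\zeta)=\partial_{w_1}\partial_{w_2}\partial_{w_3}\partial_{w_4}f(\lambda_0,w_1x,w_2\xi,w_3y,w_4\zeta)\big|_{w=0}$$
has norm at most $16\|f\|_K$. Put $Tf=(B_f(e_i,r_i,e_j,r_j))_{i,j}$. Then $TS=I$ and $\|Tf\|\le48\|f\|_K$. Take $h=\lambda$ and let $\lambda_0\to1$. ∎

**Lemma 4.** *$M_n$ escapes in $B_{\ell_1^N}$ with constant $8$, where $N=2n+1$.*

*Proof.* The map $\sigma(z)=(z_1^2,\dots,z_N^2)$ identifies $H^\infty(B_{\ell_1^N})$ isometrically with the bounded holomorphic functions on the Euclidean ball that are invariant under the group $G$ of sign changes.

Let $p=N^{-1/2}(1,\dots,1)$. Choose unitary coordinates $(w,s,t)\in\mathbb C\times\mathbb C^n\times\mathbb C^n$ with $w=\langle z,p\rangle$. For even $k\ge4$ and $a\in M_n$, put
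$$f_a=kw^k\sum_{i,j}a_{ij}s_it_j .$$
This function is even. On the ball we have $|s||t|\le1-|w|$, so
$$|f_a|\le k|w|^k(1-|w|)\|a\|\le\|a\|/e .$$
Define $S_ka$ by $(S_ka)\circ\sigma=\sum_{\gamma\in G/\{\pm1\}}f_a\circ\gamma$.

The lines $\mathbb C\gamma p$, for $\gamma\in G/\{\pm1\}$, are distinct. By compactness there is $c<1$, independent of $k$, such that at each point of the ball at most one of the numbers $|w\circ\gamma|$ exceeds $c$. Hence $\|S_k\|\le e^{-1}+2^Nkc^k\le1$ for large $k$.

Let $u_k(s,t)$ be the point with coordinates $(1-2/k,\ s/\sqrt k,\ t/\sqrt k)$. The sets $u_k(\Gamma_n)$ lie in the open ball and shrink to $p$. Put
$$K_k=\sigma(u_k(\Gamma_n)),\qquad T_kf=\mathcal D(f\circ\sigma\circ u_k).$$
By (1), $\|T_kf\|\le\|f\|_{K_k}$, and for large $k$,
$$\|T_kS_k-(1-2/k)^kI\|\le2^Nkc^k .$$
So $T_kS_k\to e^{-2}I$. For large $k$, the pair $(S_k,(T_kS_k)^{-1}T_k)$ is therefore an $8$-copy of $M_n$ on $K_k$. Finally, $h(x)=\sum x_j$ satisfies $\|1-h\|_{K_k}\to0$. ∎

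### 3.2. Cases (i) and (ii)

By the Maurey–Pisier theorem [DJT, Chapter 14], a space without finite cotype contains almost isometric copies of every $\ell_\infty^N$.

Fix $n$. Let $E=\ell_\infty^N$ in case (i) and $E=\ell_1^N$ in case (ii), with $N$ from Lemma 3 or Lemma 4. For every $0<r<1$ there are linear contractions
$$u:E\to X,\qquad v:X\to E,\qquad vu=rI .$$
In case (i), take an almost isometric embedding $u$ and extend $ru^{-1}$ by Hahn–Banach. In case (ii), take $j:\ell_\infty^N\to X^*$ with $r'\|a\|\le\|ja\|\le\|a\|$, where $r<r'<1$, and put $v=j^*|_X$. Then $v(B_X)\supset r'B_E$, and we let $ue_i\in B_X$ be a preimage of $re_i$.

Given $\varepsilon>0$, take $S,T,K,h$ witnessing that $M_n$ escapes in $B_E$ with constant $48$. Put
$$S'a=(Sa)\circ v,\qquad T'f=T(f\circ u).$$
Then $\|S'\|\le1$ and $\|T'f\|\le48\|f\|_{u(K)}$. As $r\to1$,
$$T'S'a=T\big((Sa)(r\,\cdot)\big)\to a,\qquad \|1-h\circ v\|_{u(K)}\to\|1-h\|_K<\varepsilon .$$
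Replacing $T'$ by $(T'S')^{-1}T'$ shows that $M_n$ escapes in $B_X$ with constant $96$. Proposition 2 and (F1) complete these two cases.

### 3.3. Case (iii)

We use two facts about an infinite-dimensional $K$-convex space $X$, due to Pisier and to Figiel and Tomczak-Jaegermann [DJT, Chapters 13 and 19].

* $X^*$ has type $p$ for some $p>1$.
* There is $L$ such that, for every $m$, there are operators $u:\ell_2^m\to X$ and $v:X\to\ell_2^m$ with $vu=I$, $\|u\|\le1$ and $\|v\|\le L$.

By starting with a larger $m$ and restricting $u$, we can place its range in any given closed subspace of finite codimension.

We also need a normalized weakly null sequence $(\phi_k)$ in $X^*$ and an integer $q$ with
$$\sup_{x\in B_X}\sum_k|\phi_k(x)|^q<\infty.\tag{2}$$
This is known (compare [FJ]); we recall the argument. Since $X^*$ does not contain $\ell_1$, Rosenthal's theorem gives a normalized weakly null sequence. By the Brunel–Sucheston theorem [BL], a subsequence has an unconditional spreading model. After thinning, any $2^l$ terms with indices greater than $l$ are unconditional, with a constant independent of $l$.

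Let $I$ be a set of $N$ indices, where $2^{l-1}<N\le2^l$. Separating the indices at most $l$ and using type $p$, we get
$$\Big\|\sum_{k\in I}\theta_k\phi_k\Big\|\le l+AN^{1/p}\le A'N^{1/p}\qquad(|\theta_k|=1).$$
So, for $x\in B_X$, the $N$-th largest of the numbers $|\phi_k(x)|$ is at most $A'N^{1/p-1}$. This gives (2) for $q>p/(p-1)$.

Put $C=25L^2$. We choose a subsequence $(\psi_n)$ of $(\phi_k)$ and compact sets $K_n$ inductively, and we set $g_n=(5\psi_n)^q$.

Let $W=\operatorname{span}(\psi_1,\dots,\psi_{n-1})$. Since $(\phi_k)$ is normalized and weakly null, $\liminf_k\operatorname{dist}(\phi_k,W)\ge1/2$, and $\phi_k\to0$ uniformly on compact sets. Hence we can choose $\psi_n$ and $x_n\in X$ such that $W$ annihilates $x_n$ and
$$\|x_n\|\le3,\qquad\psi_n(x_n)=1,\qquad |g_n|\le\frac{2^{-n}}{2C}\ \text{ on }K_1\cup\dots\cup K_{n-1}.$$
Take $u,v$ as above with $m=2n$, such that $\psi_1,\dots,\psi_n$ annihilate the range of $u$. Define
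$$\kappa(s,t)=\frac{x_n+u(s,t)}5,\qquad K_n=\kappa(\Gamma_n)\subset B_X,$$
$$S_na(x)=L^{-2}\sum_{i,j}a_{ij}(vx)_i(vx)_{n+j},\qquad T_nf=C\,\mathcal D(f\circ\kappa).$$
By (1), this is a $C$-copy of $M_n$ on $K_n$.

On $K_n$ we have $g_n=1$, $g_k=0$ for $k<n$, and $\sum_{k>n}|g_k|\le1/(2C)$. By (2), Lemma 1 applies. With (F1), this proves Theorem B. ∎

### 3.4. Proof of Corollary C

Suppose that $H^\infty(B_X)$ has the AP. The map $f\mapsto df(0)$ shows that $X^*$ is a factor of it. So $X^*$ has the AP, and hence so do $X$ and its underlying real space. Cotype and $K$-convexity do not depend on the scalar field, and the real dual of $X$ is real-isometric to $X^*$. By [OA], one of (i)–(iii) holds. This contradicts Theorem B. ∎

## 4. A smooth domain in $\mathbb C^3$

Consider the nonzero subspaces of the spaces $\ell_\infty^N$ that are spanned by vectors with entries in $\mathbb Q+i\mathbb Q$. For the rest of the paper, $(F_n)$ lists each of them infinitely often.

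Every nonzero finite-dimensional normed space is $2$-isomorphic to some $F_n$. By Proposition 2 and (F2), the conclusion of Theorem A therefore holds for any $U$ in which **all the $F_n$ escape with a common constant**.

### 4.1. Finite-dimensional spaces as weighted spaces in two variables

**Lemma 5.** *Let $F$ be a nonzero subspace of $\ell_\infty^N$. There is an injective linear map $y\mapsto P_y$ from $F$ to the polynomials on $\mathbb C^2$ with the following property. If $\Phi=\max_{y\in F,\,\|y\|\le1}|P_y|$, then every entire function $f$ with $|f|\le\Phi$ equals $P_y$ for some $y\in F$ with $\|y\|\le1$.*

*Proof.* After repeating each coordinate twice, we may assume that $N\ge2$ and that $F$ contains no coordinate vector. Write $F$ as the kernel of a finite matrix $(c_{ij})$ and put $c_j(z_1)=\sum_ic_{ij}z_1^i$. Each $c_j$ is a nonzero polynomial, and
$$y\in F\iff\sum_jy_jc_j\equiv0 .$$

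Let $\omega_j(z_2)=\prod_{1\le l\le N,\ l\ne j}(z_2-l)$. For $y\in\mathbb C^N$ define
$$P_y(z_1,z_2)=\sum_jy_j\,c_j(z_1)\,\omega_j(z_2).$$
Then $P_y(z_1,j)=y_jc_j(z_1)\omega_j(j)$, so the map is injective. The coefficient of $z_2^{N-1}$ in $P_y$ vanishes identically exactly when $y\in F$. Consequently
$$\Phi(z_1,j)\le|c_j(z_1)\omega_j(j)|,\qquad \Phi(z_1,z_2)=O(|z_2|^{N-2})\ \text{ for fixed }z_1 .$$

Let $f$ be entire with $|f|\le\Phi$. The first bound and Liouville's theorem give $f(z_1,j)=y_jc_j(z_1)\omega_j(j)$ for constants with $|y_j|\le1$. The second bound shows that $f(z_1,\cdot)$ is a polynomial of degree at most $N-2$. Lagrange interpolation gives $f=P_y$, and the degree bound gives $y\in F$. ∎

Let $\mathbb B$ be the unit ball of $\mathbb C^2$, and let $\mathcal O(\cdot)$ denote the space of holomorphic functions.

**Lemma 6.** *For $F$ as above, there are a smooth $\varphi\ge0$ on $\mathbb C^2$ with $\varphi-|z|^2$ plurisubharmonic, and linear maps $P:F\to\mathcal O(\mathbb C^2)$ and $L:\mathcal O(\mathbb B)\to F$, such that*
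$$LP=I,\qquad |Py|\le\|y\|e^{\varphi}\ \text{ on }\mathbb C^2,\qquad \|Lf\|\le15\sup_{\mathbb B}|f|e^{-\varphi}.$$

*Proof.* Choose a linear map $L_0$ into $F$, depending on finitely many Taylor coefficients at $0$, with $L_0P_y=y$ for $y\in F$. There is an integer $\nu$ such that
$$f\in\mathcal O(\nu\mathbb B),\quad|f|\le\Phi+1/\nu\quad\Longrightarrow\quad\|L_0f\|\le2 .$$
Otherwise Montel's theorem would give an entire $f$ with $|f|\le\Phi$ and $\|L_0f\|\ge2$, contradicting Lemma 5.

Put
$$Py(z)=\nu P_y(\nu z),\qquad Lf=\nu^{-1}L_0\big(f(\cdot/\nu)\big),\qquad\psi(z)=\log\big(1+\nu\Phi(\nu z)\big).$$
Then $LP=I$, $|Py|\le\|y\|e^\psi$ and $\|Lf\|\le2\sup_{\mathbb B}|f|e^{-\psi}$.

The function $\psi=\sup_{\|y\|\le1}\log|1+Py|$ is continuous and plurisubharmonic. Radial mollification gives a smooth plurisubharmonic $\psi_1\ge\psi$ with $\psi_1\le\psi+1$ on $\mathbb B$. Take $\varphi=\psi_1+|z|^2$, and note that $2e^2<15$. ∎

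### 4.2. The domain

We place these weights near different boundary points of a convex domain. This way of assembling examples follows Sibony's work on the corona problem [Sib].

Let $\varphi_n,P_n,L_n$ be given by Lemma 6 for $F_n$. Choose $b_n\in\partial\mathbb D$ and $d_n>0$ such that the discs $D(b_n,2d_n)$ are disjoint. Let $\chi_n:\mathbb C\to[0,1]$ be smooth, supported in $D(b_n,2d_n)$, and equal to $1$ on $D(b_n,d_n)$. Let $\tau\ge0$ be smooth and convex on $\mathbb C^2$, with $\tau=0$ on $\overline{\mathbb B}$ and $\tau\ge2$ outside $2\mathbb B$.

For $x=(\lambda,z)$ in $W=2\mathbb D\times2\mathbb B$, put
$$\rho_0=|\lambda|^2+\tau(z)-1,\qquad\theta_n=\chi_n(\lambda)^2\varphi_n(z).$$
For suitable constants $A_n,A_n'$, the Levi form of $\theta_n$ on $W$, at a vector $(\alpha,\beta)\in\mathbb C\times\mathbb C^2$, is at least
$$\chi_n^2|\beta|^2-A_n\chi_n|\alpha||\beta|-A_n|\alpha|^2\ \ge\ -A_n'|\alpha|^2 .$$

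Set
$$\sigma_n=1+\max_{\overline{\mathbb B}}\varphi_n,\qquad J_n=e^{\sigma_n},\qquad\Pi_n=\{s:0\le\operatorname{Re}s\le\sigma_n,\ |\operatorname{Im}s|\le J_n\}.$$
Choose $k_n$ so large that:

* **(a)** $A_n'$, $\|\theta_n\|_{C^n(W)}$ and $\sup_W(\theta_n+|x\cdot\nabla\theta_n|)$ are all at most $2^{-n-1}k_n$;
* **(b)** $k_nd_n^2\ge\sup_{2\mathbb B}\varphi_n$;
* **(c)** $|s|^2<4k_n$ and $|s|/(2k_n)<\min(d_n,1/n)$ for all $s\in\Pi_n$.

Define
$$\rho=\rho_0+\sum_n\theta_n/k_n,\qquad\Omega=\{x\in W:\rho(x)<0\}.$$
By (a), $\rho$ is smooth and plurisubharmonic on $W$, and $\rho(0)<0$. Since $\rho\ge\rho_0$, the set $\Omega$ is relatively compact in $W$, and $|\lambda|<1$ on it.

Convexity gives $x\cdot\nabla\rho_0\ge\rho_0+1$. By (a), it follows that $x\cdot\nabla\rho\ge\rho+\frac12$. So each ray from $0$ meets $\{\rho=0\}$ exactly once, and transversally. Thus $\Omega$ is a bounded star-shaped pseudoconvex domain with $C^\infty$ boundary.

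### 4.3. Proof of Theorem A(1)

Let $E_n(\lambda)=\exp(2k_n(\bar b_n\lambda-1))$. On $\Omega$,
$$\log|E_n|=k_n(|\lambda|^2-1)-k_n|\lambda-b_n|^2\le-\chi_n^2\varphi_n-k_n|\lambda-b_n|^2\le-\varphi_n .$$
The last step uses $\chi_n=1$ when $|\lambda-b_n|<d_n$, and (b) otherwise. Hence $S_ny=E_n(\lambda)\,P_ny(z)$ defines a contraction $F_n\to H^\infty(\Omega)$.

Put $\lambda_n(s)=b_n(1-s/(2k_n))$, so that $E_n(\lambda_n(s))=e^{-s}$. Let
$$K_n=\{(\lambda_n(s),z):z\in\overline{\mathbb B},\ s\in\Pi_n,\ \operatorname{Re}s\ge\varphi_n(z)+1\}.$$
By (c), on $K_n$ we have
$$k_n\rho=-\operatorname{Re}s+\frac{|s|^2}{4k_n}+\varphi_n(z)<0 .$$
So $K_n$ is a compact subset of $\Omega$.

We extract the coefficient of $e^{-s}$ as one does for a Dirichlet series. For $f\in H^\infty(\Omega)$ and $z\in\mathbb B$, put
$$\Lambda_nf(z)=\frac1{2iJ_n}\int_{\sigma_n-iJ_n}^{\sigma_n+iJ_n}f(\lambda_n(s),z)\,e^s\,ds .$$
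Then $\Lambda_nf\in\mathcal O(\mathbb B)$ and $\Lambda_nS_ny=P_ny$.

For fixed $z$, move the segment of integration to $\operatorname{Re}s=\varphi_n(z)+1$. The new vertical segment contributes at most $e^{\varphi_n(z)+1}\|f\|_{K_n}$. Each of the two horizontal segments contributes at most $\frac12\|f\|_{K_n}$, because $J_n=e^{\sigma_n}$. Therefore
$$|\Lambda_nf|\le4e^{\varphi_n}\|f\|_{K_n}.$$

Thus $(S_n,L_n\Lambda_n)$ is a $60$-copy of $F_n$ on $K_n$. The function $h=\bar b_n\lambda$ maps $\Omega$ into $\mathbb D$, vanishes at $0$, and satisfies $\|1-h\|_{K_n}<1/n$. Since each space occurs infinitely often in the list, all the $F_n$ escape with constant $60$. ∎

## 5. A Riemann surface and a domain in $\mathbb C^2$

### 5.1. One building block

Fix a nonzero finite-dimensional space $F$. Identify $E=F^*$ with $\mathbb C^d$, so that the elements $y\in F$ are linear forms $y(z)$. Choose a finite set $A\subset\mathbb C$ containing $0$, with $m=|A|\ge2$, such that $A'=A^d\cap\frac12B_E$ satisfies
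$$\|y\|\le3\max_{a\in A'}|y(a)|\qquad(y\in F).$$

Put $Q(\zeta,w)=\prod_{\alpha\in A}(w-\alpha\zeta)$ and
$$V_t=\{(\zeta,z)\in\mathbb C\times\mathbb C^d:\ Q(\zeta,z_j)=t_j\text{ for }1\le j\le d\}.$$
By Sard's theorem, we may let $t\to0$ through regular values of the defining map. Then $V_t$ is a smooth curve, and $\zeta:V_t\to\mathbb C$ is proper with finite fibres.

The polynomial $Q$ is homogeneous and $Q(1,\cdot)$ has simple roots. Hence, for each $\delta>0$ and all small $t$, the part of $V_t$ over $\{|\zeta|\ge\delta\}$ consists of $m^d$ disjoint holomorphic graphs $z=z_{a,t}(\zeta)$, indexed by $a\in A^d$. They satisfy
$$\sup_{|\zeta|\ge\delta}|z_{a,t}(\zeta)-a\zeta|\to0\qquad(t\to0).\tag{3}$$
Also, at every point of $V_t$, the coordinate $z_j$ is within $|t_j|^{1/m}$ of $A\zeta$. So we can fix $0<r<1/4$ such that, for all small $t$,
$$V_t^0:=V_t\cap\{|\zeta|<2r\}\subset\mathbb C\times\tfrac12B_E .$$

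**Extension and compactness.** Every $f\in\mathcal O(V_t^0)$ has a unique holomorphic extension to $\{|\zeta|<2r\}\times\mathbb C^d$ of the form
$$\tilde f=\sum_{\beta\in\{0,\dots,m-1\}^d}f_\beta(\zeta)z^\beta .$$
For existence, extend $f$ by Cartan's Theorem B and divide successively by the monic polynomials $Q(\zeta,z_j)-t_j$. Uniqueness follows from Lagrange interpolation on the fibres over $|\zeta|=r$, which are product grids.

By (3), these grids are uniformly separated. So if $|f|\le1$ over $|\zeta|=r$, then the $f_\beta$ are bounded independently of $t$ on that circle, and hence inside it. Montel's theorem now gives the following.

> $(*)$ Suppose that $t\to0$, that $f_t\in\mathcal O(V_t^0)$, and that $|f_t|\le1$ over $|\zeta|=r$. Along a subsequence, $\tilde f_t$ converges locally uniformly on $\{|\zeta|<r\}\times\mathbb C^d$ to a holomorphic function $G$. Moreover $f_t(\zeta,z_{a,t}(\zeta))\to G(\zeta,a\zeta)$ for $a\in A^d$ and $0<|\zeta|<r$.

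**$V_t^0$ is connected for small $t$.** Otherwise, apply $(*)$ with $f_t$ the indicator of one component. Along a subsequence, $f_t$ equals a fixed constant $\epsilon_a\in\{0,1\}$ on the graph indexed by $a$ over $r/2<|\zeta|<r$. Both values occur, because every component projects onto the disc. But $G(\zeta,a\zeta)\equiv\epsilon_a$ gives $\epsilon_a=G(0)$ for all $a$, a contradiction.

Let $W_t$ be the component of $V_t\cap(\mathbb C\times B_E)$ containing $V_t^0$. By (3), for small $t$ it contains the compact set
$$K_t=(V_t\cap\{|\zeta|\le r\})\ \cup\ \{(\zeta,z_{a,t}(\zeta)):a\in A',\ r\le|\zeta|\le1\}.$$
It also contains the graph indexed by $a=0$ over $|\zeta|\ge r$. All the other graphs leave $\mathbb C\times B_E$ for large $|\zeta|$. So, for some $\varrho>1$,
$$\zeta:W_t\cap\{|\zeta|>\varrho\}\to\{|\zeta|>\varrho\}\ \text{ is biholomorphic.}\tag{4}$$

**Recovering $F$.** For $f$ holomorphic on $W_t\cap\{|\zeta|<2\varrho\}$, put $T_tf=d_z\tilde f(0,0)\in E^*=F$. We claim that, for small $t$,
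$$T_t(y\circ z)=y\quad(y\in F),\qquad\|T_tf\|\le7\|f\|_{K_t}.\tag{5}$$
The identity holds because $m\ge2$.

If the inequality failed for arbitrarily small $t$, we could apply $(*)$ to functions with $\|f_t\|_{K_t}\le1$ and $\|T_tf_t\|>7$. The limit satisfies $\|d_zG(0)\|\ge7$.

For $a\in A'$, apply Montel's theorem to $f_t(\zeta,z_{a,t}(\zeta))$ on $r/2<|\zeta|<1$. It shows that $G(\zeta,a\zeta)$ extends holomorphically to $\mathbb D$, with modulus at most $1$. Therefore
$$|\partial_\zeta G(0)+d_zG(0)(a)|\le1\qquad(a\in A').$$
Since $0\in A'$, this gives $|d_zG(0)(a)|\le2$ on $A'$. Hence $\|d_zG(0)\|\le6$, a contradiction. This proves (5).

### 5.2. Proof of Theorem A(2)

For each $F_n$, fix a small $t$ as above. Denote the resulting surface by $W_n$, and the radius in (4) by $\varrho_n$. Choose discs $D_n=D(c_n,2\varrho_nr_n)$ that converge to the point $1$ and have disjoint closures in $\mathbb D\setminus\{0\}$.

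Glue the surfaces $W_n\cap\{|\zeta|<2\varrho_n\}$ to $\mathbb D\setminus\bigcup_n\overline{D(c_n,\varrho_nr_n)}$ along the annuli $\varrho_n<|\zeta|<2\varrho_n$, using (4) and the map $\zeta\mapsto c_n+r_n\zeta$. We obtain a connected open Riemann surface $R$ with a holomorphic map $\pi:R\to\mathbb D$. Let $o$ be the point over $0$.

Define $q_n:R\to W_n$ to be the identity on the $n$-th inserted piece. Where $|\pi-c_n|>\varrho_nr_n$, let $q_n$ be the unique point of $W_n$ with $\zeta=(\pi-c_n)/r_n$. The two definitions agree on the overlap, so $q_n$ is holomorphic.

Put $S_ny=y\circ z\circ q_n$. Since $z(W_n)$ lies in the unit ball of $F_n^*$, we have $\|S_n\|\le1$. By (5), we obtain a $7$-copy of $F_n$ on a compact subset of $\pi^{-1}(D_n)$. Taking $h=\pi$ shows that all the $F_n$ escape in $R$ with constant $7$. ∎

### 5.3. Proof of Theorem A(3)

Choose $y_n\in F_n$ with $\|y_n\|\le2^{-n}$ that is injective on the grid $A^d$ used for $F_n$. For the corresponding curve $V_t$, let
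$$\Delta_n(\zeta)=\prod_{\mu\ne\nu}\big(y_n(z^\mu)-y_n(z^\nu)\big),$$
where the $z^\mu$ are the $m^d$ points of the fibre over $\zeta$, counted with multiplicity. This expression is symmetric in the roots of each $Q(\zeta,\cdot)-t_j$, so it is a polynomial in $\zeta$. By (3), it is nonzero for large $|\zeta|$. Hence
$$Z=\bigcup_n\{\lambda\in D_n:\Delta_n((\lambda-c_n)/r_n)=0\}$$
is closed and discrete in $\mathbb D$. The surface $R'=R\setminus\pi^{-1}(Z)$ is connected, and $H^\infty(R')=H^\infty(R)$ by the removable singularity theorem.

Let $w=\sum_nS_ny_n$, so that $|w|\le1$. Over $D_n$, the function $w-y_n\circ z$ is a holomorphic function of $\pi$. Outside the discs $D_n$, the surface has only one sheet. Thus, over any sufficiently small disc in $\mathbb D\setminus Z$, the map $(\pi,w)$ identifies $R'$ with an open subset of a finite union of disjoint holomorphic graphs. So $(\pi,w)$ embeds $R'$ as a locally closed complex submanifold $M$ of $\mathbb D\times2\mathbb D$.

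Being an open Riemann surface, $M$ is Stein. Siu [Siu, Main Theorem and Corollary 1] proved that a Stein submanifold of a complex manifold has arbitrarily small Stein neighbourhoods that retract holomorphically onto it. Take such a neighbourhood of $M$ in $\mathbb D\times2\mathbb D$, and let $\Omega'$ be its component containing $M$.

Then $\Omega'$ is a bounded pseudoconvex domain in $\mathbb C^2$. Composition with the retraction, followed by restriction to $M$, is the identity on $H^\infty(M)$. Hence $H^\infty(R)\cong H^\infty(M)$ is a factor of $H^\infty(\Omega')$, and part (3) follows from part (2). ∎
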